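\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\mathop{\mathrm{Res}}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\sd}{\mathbf{s}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\fib}{\mathfrak{f}}
\newcommand{\cO}{\mathcal{O}}
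\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{\hfill$\Box$\par\medskip}

\begin{document}
\sloppy

\begin{center}
{\Large\textbf{Rational differential systems and topological recursion\\[3pt] beyond the topological type}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}
We consider an arbitrary linear differential system with rational coefficients whose semiclassical spectral curve is irreducible. We prove that its WKB kernel and correlators are given, to all orders in $\hbar$, by a theta series built from the topological recursion of that curve. The expansion is not assumed to be of topological type (TT), and the genus and the orders of ramification are arbitrary. Singular points of the curve and poles of the system may contribute a further operator, which is explicit, local, and absent for generic systems. We deduce a necessary and sufficient condition for TT, answering a question of Berg\`ere, Borot and Eynard: TT holds if and only if the curve has genus $0$ and the first three correlators have no poles away from the ramification points, except on the diagonal. We also classify the systems for which the local operator is absent.

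\section{Introduction}

Consider a differential system
\begin{equation}\label{sys}
\hbar\,\partial_x\mathbf{\Psi}(x)=\bL(x)\mathbf{\Psi}(x),\qquad \bL(x)=\sum_{k\geq0}\hbar^k\,\bL^{[k]}(x),
\end{equation}
where the $\bL^{[k]}$ are $d\times d$ matrices of rational functions. Their poles lie in a fixed finite set $\cP$, which we take to contain $\infty$. Our only assumption is that $\det(y-\bL^{[0]}(x))$ is irreducible over $\C(x)$.

Berg\`ere, Borot and Eynard attached a kernel and a family of correlators to the WKB solution of \eqref{sys}. They proved that, if the expansion of the correlators is of topological type (TT), its coefficients obey the topological recursion up to an undetermined holomorphic part \cite[Theorem 3.1]{BBE}. They asked for a criterion guaranteeing TT, and for the conditions which fix the holomorphic part in positive genus. In this article we remove the TT hypothesis and answer both questions.

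\subsection{Outline}

The article has three parts.

Section~\ref{S2} extracts three pieces of data from the system: a meromorphic form $\eta$ on the spectral curve, a vector $\nu$ of WKB periods, and a finite set of \emph{defects}. A defect is a point, other than a smooth ramification point, where the WKB projector is singular. Defects can only lie at singular points of the curve or above $\cP$, and a generic system has none.

Section~\ref{S3} states the main result, Theorem~\ref{main}, and Section~\ref{S4} proves it. In the absence of defects, it gives the non-connected correlators as
\[
\overline\omega_n=\frac{\sum_{\bk\in\mathbb Z^\gen}\e^{\ii\pi\bk\cdot\tau\bk+2\ii\pi\bk\cdot\nu}\,Z(\alpha_\bk)\,\overline\Omega_n(\,\cdot\,;\alpha_\bk)}{\sum_{\bk\in\mathbb Z^\gen}\e^{\ii\pi\bk\cdot\tau\bk+2\ii\pi\bk\cdot\nu}\,Z(\alpha_\bk)},\qquad \alpha_\bk=\eta+2\ii\pi\,\bk\cdot\bh .
\]
Here $\bh$ is the basis of normalized holomorphic forms, and $Z(\alpha)$ and $\overline\Omega_n(\,\cdot\,;\alpha)$ are the partition function and the correlators of the topological recursion in a background form $\alpha$. When there are defects, a local operator acts on the numerator and the denominator. The theorem also gives the kernel, hence the WKB solution itself.

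Section~\ref{S5} contains the criterion for TT (Theorem~\ref{crit}). It shows that TT never holds in positive genus. In genus $0$, the parity axiom and the $\hbar^{n-2}$ axiom follow from the pole axiom. Theorem~\ref{class} then classifies the systems without defects by the pair $(\eta,\nu)$. Examples are given in Section~\ref{S6}.

\subsection{Comments}

After \cite{BBE}, TT was proved for the Painlev\'e systems \cite{IMS} and for isomonodromic $\mathfrak{sl}_2$ systems with rational spectral curve \cite{MO20}. The closest earlier result in arbitrary rank is due to Belliard, Eynard and Marchal \cite{BEM}. They derive TT from six assumptions, which include genus $0$ and an auxiliary equation in a time variable, and they leave positive genus open. One of their assumptions was sharpened in \cite{BBKN} for the curves $x=z^r$, $y=z^{s-r}$. The inductive use of loop equations in Lemma~\ref{uniq} follows the method of these works.

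The theta series above is not new as an object. It is the non-perturbative topological recursion of \cite{Eyn,EM}, and Borot and Eynard conjectured that it defines an integrable system \cite{BoE}. Starting from a curve, the recursion has been used to construct differential equations in genus $0$ \cite{BE17}, in genus $1$ \cite{Iwa,GZ}, for hyperelliptic curves \cite{EG,MO22}, and for admissible curves with simple ramification \cite{EGMO}. Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin proved its KP integrability \cite{A1}, and extended this to convolutions with other KP integrable data \cite{A2}. All these results go from the curve to a system or a hierarchy, and the existence half of Theorem~\ref{class} overlaps with them. Theorem~\ref{main} goes in the opposite direction and applies to every system. To our knowledge this converse is new, and its proof does not use the results just listed. The obstruction to TT in positive genus is of the same nature as the one found in \cite{A3} for the KP integrability of the ordinary recursion.

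The proof borrows from the theory of free fermions. Describing a differential equation by a lattice stable under two operators goes back to Kac and Schwarz \cite{KS}. Lemma~\ref{det} is a variant of Fay's identity \cite{Fay}. The idea of encoding the recursion in operators placed at the ramification points appears in \cite{KO}, and a related construction of tau functions is given in \cite{HN}.

All our statements concern formal series in $\hbar$, and we do not address their summation. We run the recursion only at smooth ramification points away from $\cP$. Cusps and hard edges are covered by Theorem~\ref{main} as defects, so we do not recover the recursion of \cite{BBKN} at such points.

\section{WKB solutions and their abelian data}\label{S2}

\subsection{Projector, kernel and correlators}

Let $\Sigma$ be the compact Riemann surface of the curve $\det(y-\bL^{[0]}(x))=0$, and $\gen$ its genus. We write $X^{[k]}$ for the coefficient of $\hbar^k$ in a series $X$. A series is called holomorphic or meromorphic if all its coefficients are. Near $p\in\Sigma$ we put $\xi=x-x(p)$, or $\xi=1/x$ if $x(p)=\infty$, and we use a coordinate $\zeta$ with $\xi=\zeta^e$. The set of the $e$ points near $p$ above a given $x$ is denoted $\fib_p(x)$. Rings of holomorphic germs are denoted $\cO_p$ and $\cO_{x(p)}$.

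The WKB construction \cite[Section 3]{BBE} gives a series $\bP(z)$, meromorphic on $\Sigma$, such that $\bP^2=\bP$, $\hbar\,\partial_x\bP=[\bL,\bP]$, and $\bP^{[0]}(z)$ is the eigenprojector of $\bL^{[0]}$ for the eigenvalue $y(z)$. It is unique, because
\begin{equation}\label{rec}
\begin{aligned}
[\bL^{[0]},\bP^{[k]}]&=\partial_x\bP^{[k-1]}-\sum_{j=1}^k[\bL^{[j]},\bP^{[k-j]}],\\
\bP^{[0]}\bP^{[k]}+\bP^{[k]}\bP^{[0]}-\bP^{[k]}&=-\sum_{0<j<k}\bP^{[j]}\bP^{[k-j]}
\end{aligned}
\end{equation}
determine respectively the off-diagonal and the diagonal blocks of $\bP^{[k]}$ relative to $\bP^{[0]}$. The projectors at the $d$ points of a fibre of $x$ have rank one, are mutually orthogonal, and sum to $\mathbf 1$.

Write $\bP=\psi\phi$, with a column $\psi$ and a row $\phi$ whose first entry is $1$. The entries of $\phi^{[0]}$ form a basis of the function field of $\Sigma$ over $\C(x)$, and so do those of $\psi^{[0]}$. There is a meromorphic $\lambda=y+O(\hbar)$ with $\hbar\,\partial_x\phi=\lambda\phi-\phi\bL$. We define the multivalued half-differentials
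\[
\hat\phi=\phi\,\sqrt{\dd x}\;\e^{\hbar^{-1}\int(y-\lambda)\dd x},\qquad \hat\psi=\psi\,\sqrt{\dd x}\;\e^{-\hbar^{-1}\int(y-\lambda)\dd x}.
\]
Rescaling $\phi$ by a function only changes $\hat\phi$ by a constant, and
\begin{equation}\label{ode}
(y-\hbar\,\partial_x)\big(\hat\phi/\sqrt{\dd x}\big)=\big(\hat\phi/\sqrt{\dd x}\big)\bL .
\end{equation}
The \emph{kernel} is
\[
K(z,z')=\frac{\hat\phi(z)\hat\psi(z')}{x(z)-x(z')}.
\]
Multiplied by $\exp(-\hbar^{-1}\int_{z'}^zy\,\dd x)/\sqrt{\dd x\,\dd x'}$, it gives the entries of the kernel $\mathbf\Psi^{-1}(x)\mathbf\Psi(x')/(x-x')$ of \cite{BBE}.

For any kernel with a simple pole of residue $1$ on the diagonal, the \emph{non-connected correlator} $\overline\omega_n(z_1,\dots,z_n)$ is the constant term of $\det K(z_a,z'_b)$ in the variables $x(z_a)-x(z'_a)$. The \emph{correlators} $\omega_n$ are defined by
\begin{equation}\label{conn}
\overline\omega_n(z_1,\dots,z_n)=\sum_{\text{partitions }\pi\text{ of }\{1,\dots,n\}}\ \prod_{I\in\pi}\omega_{|I|}(z_I).
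\end{equation}
For the system \eqref{sys}, this gives
\begin{equation}\label{om1}
\omega_1=-\hbar^{-1}\big(\Tr\bP\bL-y\big)\dd x,\qquad \omega_n=(-1)^{n+1}\sum_{n\text{-cycles }\varsigma}\ \prod_{a}K(z_a,z_{\varsigma(a)})\quad(n\geq2).
\end{equation}
These are the correlators of \cite{BBE}, except that the term $-\hbar^{-1}y\,\dd x$ has been removed from $\omega_1$.

\subsection{Ramification points and defects}

\begin{definition}
Let $\rr$ be the set of zeroes of $\dd x$ which do not lie above $\cP$ and at which the plane curve is smooth. A \emph{defect} is a point $p\in\Sigma\setminus\rr$ at which $\bP\,\dd\xi$ is not holomorphic. The set of defects is denoted $\sd$.
\end{definition}

Thus, for $r\in\rr$, we have $\dd y(r)\neq0$, and $r$ is the only point of $\Sigma$ above $(x(r),y(r))$. The order $e$ of ramification is arbitrary. The next two statements are proved in Appendix~\ref{AppA}.

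\begin{proposition}\label{suff}
A point $p\notin\rr$ is not a defect in each of the following cases.
\begin{itemize}
\item[(a)] $x(p)\notin\cP$ and the plane curve is smooth at $p$.
\item[(b)] For some $m\geq1$ and some $\bD=\mathrm{diag}(\zeta^{m_1},\dots,\zeta^{m_d})$ with integers $0\leq m_i<e$, the series $\bA=\zeta^m\frac{\dd x}{\dd\zeta}\bD^{-1}\bL\bD$ is holomorphic at $p$, and the value of $\zeta^my\frac{\dd x}{\dd\zeta}$ at $p$ is a simple eigenvalue of $\bA^{[0]}(p)$.
\item[(c)] $\bL$ belongs to a holomorphic family with $\hbar\,\partial_t\bL-\hbar\,\partial_x\bM=[\bM,\bL]$, where $\bM$ is holomorphic in $(x,t)$ near the point considered, and $\bP^{[0]}$ is the projector on an eigenvalue of $\bM^{[0]}$ which is simple at that point.
\end{itemize}
\end{proposition}

By (a), the set $\sd$ is finite. Case (c) is the argument of \cite[Section 5.8]{BBE} and \cite{BEM}. We write $H_p$ for the space of meromorphic germs of half-differentials at $p$, and $H_p^+$ for the holomorphic ones.

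\begin{lemma}\label{local}
Let $r\in\rr$. There is a holomorphic gauge transformation $\bG(x)$ near $x(r)$ which makes the system block diagonal, with a first block $\bL_r$ of size $e$, such that $\hat\phi\bG=(\hat\phi_r,0)$ near $r$ and $\hat\phi\bG=(0,*)$ near the other points of the fibre. The entries of $\hat\phi_r$ belong to $H_r[[\hbar]]$, and $\hat\phi_r^{[0]}$ is the product of $(1,\zeta,\dots,\zeta^{e-1})$ with a non-vanishing holomorphic half-differential.
\end{lemma}

Let $\Lambda_r$ be the $\cO_{x(r)}[[\hbar]]$-module generated by the entries of $\hat\phi_r$. Modulo $\hbar$, it equals $H_r^+$.

\subsection{Spinors and lattices}\label{S23}

We use the standard function theory of \cite{Fay}. Fix a symplectic basis of cycles $(\mathcal A_j,\mathcal B_j)$. Let $\bh=(h_1,\dots,h_\gen)$ be the normalized holomorphic forms, $\tau$ the period matrix, and $\theta(w)=\sum_{\bk\in\mathbb Z^\gen}\e^{\ii\pi\bk\cdot\tau\bk+2\ii\pi\bk\cdot w}$. Let $E$ be the prime form and $B=\dd_1\dd_2\ln E$. For two lists $u,v$ of equally many points of the universal cover, we put $\int_v^u=\sum_i\int_{v_i}^{u_i}$ and
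\[
B_{u,v}(z)=\int_v^uB(z,\cdot),\qquad \cE(u;v)=\frac{\prod_{i<j}E(u_i,u_j)E(v_j,v_i)}{\prod_{i,j}E(u_i,v_j)}.
\]
Concatenation of lists obeys
\begin{equation}\label{fact}
\cE(u',u;v',v)=\cE(u';v')\,\cE(u;v)\,\exp\int_v^uB_{u',v'}.
\end{equation}

For $\nu\in\C^\gen[[\hbar]]$, a \emph{$\nu$-spinor} is a meromorphic half-differential on the universal cover with the same multipliers as $z\mapsto\theta(\nu+\int_{z'}^z\bh)/E(z,z')$. Relative to a $0$-spinor, these multipliers are $1$ along $\mathcal A_j$ and $\e^{-2\ii\pi\nu_j}$ along $\mathcal B_j$. The lowest coefficient of a $\nu$-spinor is a section of a line bundle $\cS_\nu$ of degree $\gen-1$, which depends only on $\nu^{[0]}$. By Riemann's theorem, $\cS_\nu(\sum v_i-\sum u_i)$ has a non-zero holomorphic section if and only if $\theta(\nu^{[0]}+\int_v^u\bh)=0$. Germs of spinors are taken at a fixed lift of each point.

\begin{proposition}\label{abel}
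There are a meromorphic form $\eta$, holomorphic at $\rr$, and a vector $\nu\in\C^\gen[[\hbar]]$ with the following properties. The entries of $f=\hat\phi\,\e^{-\int\eta}$ are $\nu$-spinors. For $x_0\in\widehat\C$, let $\Lambda_{x_0}\subset\bigoplus_{x(p)=x_0}H_p[[\hbar]]$ be the $\cO_{x_0}[[\hbar]]$-module generated by the entries of $f$, or of $f/x$ if $x_0=\infty$. Then $\Lambda_{x_0}$ is the direct sum of
\begin{itemize}
\item[$\bullet$] $H_p^+[[\hbar]]$ for each point $p\notin\rr\cup\sd$ of the fibre,
\item[$\bullet$] $\e^{-\int_r\eta}\Lambda_r$ for each point $r\in\rr$ of the fibre,
\item[$\bullet$] a module supported at the defects of the fibre.
\end{itemize}
\end{proposition}

\pf Let $p\notin\rr\cup\sd$. For $a\in\cO_p$, the matrix $\bP_a(x)=\sum_{z\in\fib_p(x)}a(z)\bP(z)$ is holomorphic at $x(p)$, because the trace of a holomorphic form is holomorphic. Right multiplication by $\bP_a$ multiplies $\phi$ by $a$ near $p$, and kills $\phi$ near the other points of the fibre. So the part of $\Lambda_{x(p)}$ at $p$ will be a direct summand and an $\cO_p[[\hbar]]$-module.

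The form $\bP^{[0]}\dd\xi$ does not vanish at $p$. Otherwise $\bP^{[0]}_{1/\zeta}$ would be holomorphic and have an unbounded eigenvalue. Hence some entry $\bP_{ij}\,\dd\xi/\dd\zeta$ is a unit. The ratios $\phi_l/\phi_j=\bP_{il}/\bP_{ij}$ are then holomorphic, and the summand at $p$ is generated by the $j$-th entry. At $p\in\rr$ the splitting comes from Lemma~\ref{local}, and we choose $j$ so that $\phi_j^{[0]}$ has minimal order.

Fix a non-zero $0$-spinor $\sigma$ independent of $\hbar$, and put
\[
\beta=\hbar^{-1}(y-\lambda)\dd x+\tfrac12\,\dd\ln(\dd x/\sigma^2),\qquad\text{so that}\quad\hat\phi=\phi\,\sigma\,\e^{\int\beta}.
\]
For $p\notin\sd$, let $\gamma_p=\phi_j\sigma/\sqrt{\dd\zeta}$, divided by $x$ if $x(p)=\infty$, and let $n_p$ be the order of $\gamma_p^{[0]}$ at $p$. We require $\eta$ to be holomorphic at $\rr$, to have the principal part of $\beta+\dd\ln\gamma_p$ at $p\notin\rr\cup\sd$, and that of $\beta+n_p\,\dd\zeta/\zeta$ at $p\in\sd$, for integers $n_p$ to be chosen. Only finitely many of these principal parts are non-zero. At every point the prescribed residue equals $\Res_p\beta+n_p$; at $\rr$ this follows from Lemma~\ref{local}. So $\eta$ exists as soon as $\sum_pn_p=0$.

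If $\sd\neq\emptyset$, we choose the free integers accordingly. If $\sd=\emptyset$, consider the line bundle $\cS_0(-\sum n_p\,p)$. Its direct image by $x$ is generated by the entries of $\phi^{[0]}\sigma$, divided by $x$ at infinity, so it is isomorphic to $\cO(-1)^d$. The Euler characteristic is therefore $0$, and Riemann--Roch gives $\sum_pn_p=0$.

Finally, we fix the holomorphic part of $\eta$ and define $\nu$ by
\begin{equation}\label{periods}
\oint_{\mathcal A_j}(\eta-\beta)=0,\qquad 2\ii\pi\,\nu_j=\oint_{\mathcal B_j}(\eta-\beta).
\end{equation}
Then $f=\phi\,\sigma\,\e^{\int(\beta-\eta)}$ has the required properties. \epf

Let $\Lambda_\sd$ be the direct sum of the modules supported at the defects. We now turn such a module into an operator. Fix $N\geq1$ and work over $R=\C[\hbar]/(\hbar^N)$. Let $\Lambda$ be a finite direct sum of the above summands, supported on a set $\Gamma$. For $M$ large enough, it lies between $\bigoplus_{\Gamma}\zeta^{M}H_p^+\otimes R$ and $H^M=\bigoplus_\Gamma\zeta^{-M}H_p^+\otimes R$.

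The quotient $H^M/\Lambda$ is free over $R$. Indeed, the entries of $f$ form a basis of $\bigoplus_{x(p)=x_0}H_p\otimes R$ over the meromorphic germs in $x$. So the quotient of this space by $\Lambda_{x_0}$ is free over $R$, and so are its direct summands. Then $H^M/\Lambda$ is the kernel of a surjection between free modules over a local ring.

Hence $\Lambda$ is cut out in $H^M$ by linear forms $\ell_1,\dots,\ell_m$ which are independent modulo $\hbar$. Each of them is a finite combination of Laurent coefficients at $\Gamma$. In all the cases we use, $m=M|\Gamma|$; for $\Lambda_\sd$ this is shown in Section~\ref{S44}. Let $\ell_1^*,\dots,\ell_m^*$ be the Taylor coefficients of orders $0,\dots,M-1$ at the points of $\Gamma$. For an expression $X(u;v)$ in $m$ pairs of variables, we define
\begin{equation}\label{Lop}
\cL_\Lambda X=\ell_1\cdots\ell_m\,\ell_1^*\cdots\ell_m^*\,X,
\end{equation}
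where the $\ell_j^*$ act first, on the $v_j$, and then the $\ell_i$ act on the $u_i$. We write $\cL_\sd$ for $\cL_{\Lambda_\sd}$. It depends on finitely many Laurent coefficients of $f$ at the defects. If there is no defect, $m=0$ and $\cL_\sd$ is the identity.

\section{Reconstruction by the topological recursion}\label{S3}

\subsection{Loop equations and topological recursion}

Let $(\omega_n)_{n\geq1}$ be symmetric forms, and define $\overline\omega_n$ by \eqref{conn}. We say that they satisfy the \emph{loop equations} if, for every $r\in\rr$, every $n\geq0$ and generic $w=(w_1,\dots,w_n)$, the polynomial in $t$
\begin{equation}\label{loop}
Q_n(t,x;w)=\sum_{\emptyset\neq I\subseteq\fib_r(x)}\hbar^{|I|-1}\,\frac{\overline\omega_{|I|+n}(I,w)}{(\dd x)^{|I|}}\prod_{z\in\fib_r(x)\setminus I}\big(t-y(z)\big)
\end{equation}
has coefficients which are holomorphic at $x=x(r)$. For $e=2$, these are the linear and quadratic loop equations. They are \emph{linear} in the non-connected correlators.

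Let $\omega_n^{(g)}$ be the forms given by the topological recursion at the points of $\rr$, with $\omega_1^{(0)}=-y\,\dd x$ and $\omega_2^{(0)}=B$. We use the following known facts. For simple ramification they are in \cite{EO,BEO}, and for arbitrary order with $\dd y(r)\neq0$ they are in \cite{BE13,BBCCN}.
\begin{itemize}
\item[$\bullet$] For $2g-2+n>0$, the form $\omega_n^{(g)}$ is symmetric and satisfies
\begin{equation}\label{proj}
\omega_n^{(g)}(z_1,\dots)=\sum_{r\in\rr}\Res_{z\to r}\ \omega_n^{(g)}(z,\dots)\int_r^zB(z_1,\cdot).
\end{equation}
In particular it has poles only at $\rr$, no residues, and zero $\mathcal A$-periods.
\item[$\bullet$] The series $\omega_n^{\rm TR}=\sum_{g}\hbar^{2g-2+n}\omega_n^{(g)}$, with the term $(g,n)=(0,1)$ omitted, satisfy the loop equations.
\end{itemize}

For a meromorphic form $\alpha$ which is holomorphic at $\rr$, we put
\[
\ln Z(\alpha)=\sum_{\substack{g\geq0,\ n\geq1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\sum_{r_1,\dots,r_n\in\rr}\Res_{z_1\to r_1}\cdots\Res_{z_n\to r_n}\omega_n^{(g)}(z_1,\dots,z_n)\prod_{a=1}^n\int_{r_a}^{z_a}\alpha .
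\]
Modulo $\hbar^N$, this is a polynomial in finitely many Taylor coefficients of $\alpha$ at $\rr$, and $Z=1+O(\hbar)$. Let $\delta_z$ be the derivative with respect to $\alpha$ in the direction $B(z,\cdot)$, and put
\begin{equation}\label{Om}
\Omega_n(z_1,\dots,z_n;\alpha)=\delta_{n,1}\,\alpha(z_1)+\delta_{n,2}\,B(z_1,z_2)+\delta_{z_1}\cdots\delta_{z_n}\ln Z(\alpha).
\end{equation}
By \eqref{proj}, $\Omega_n(\,\cdot\,;0)=\omega_n^{\rm TR}$. We define $\overline\Omega_n$ as in \eqref{conn}.

\subsection{The main theorem}

With $\eta$ and $\nu$ as in Proposition~\ref{abel}, define for $\bk\in\mathbb Z^\gen$
\[
\begin{aligned}
\alpha_\bk(u;v)&=\eta+2\ii\pi\,\bk\cdot\bh+B_{u,v},\\
\mu_\bk(u;v)&=\cE(u;v)\,\exp\Big(\ii\pi\,\bk\cdot\tau\bk+2\ii\pi\,\bk\cdot\Big(\nu+\int_v^u\bh\Big)\Big)\,Z\big(\alpha_\bk(u;v)\big),
\end{aligned}
\]
and $\Theta(u;v)=\sum_\bk\mu_\bk(u;v)$. At each order in $\hbar$, the summand is a Gaussian in $\bk$ times a polynomial, so the sum converges. When the lists $u,v$ are empty, we write $\alpha_\bk$, $\mu_\bk$ and $\Theta$.

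\begin{theorem}\label{main}
Let \eqref{sys} be any system with irreducible semiclassical spectral curve, and let $N\geq1$. Then $\cL_\sd\Theta(u;v)$ is invertible modulo $\hbar^N$. For all $n\geq1$ and lists $z,z'$ of $n$ generic points, we have modulo $\hbar^N$:
\begin{align}
\det_{1\leq a,b\leq n}K(z_a,z'_b)&=\e^{\int_{z'}^z\eta}\ \frac{\cL_\sd\,\Theta(z,u;z',v)}{\cL_\sd\,\Theta(u;v)},\label{mainK}\\
\overline\omega_n(z)&=\frac{\cL_\sd\sum_\bk\mu_\bk(u;v)\,\overline\Omega_n\big(z;\alpha_\bk(u;v)\big)}{\cL_\sd\,\Theta(u;v)}.\label{mainW}
\end{align}
\end{theorem}

\begin{corollary}\label{nodef}
If there is no defect, then $\theta(\nu^{[0]})\neq0$ and, to all orders in $\hbar$,
\[
K(z,z')=\e^{\int_{z'}^z\eta}\,\frac{\Theta(z;z')}{\Theta},\qquad\overline\omega_n(z)=\frac1\Theta\sum_{\bk\in\mathbb Z^\gen}\mu_\bk\,\overline\Omega_n(z;\alpha_\bk).
\]
In particular $\omega_1-\eta$ has poles only at $\rr$, and
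\[
\oint_{\mathcal A_{j_1}}\!\!\cdots\oint_{\mathcal A_{j_n}}\omega_n=\delta_{n,1}\oint_{\mathcal A_{j_1}}\eta+\partial_{\nu_{j_1}}\cdots\partial_{\nu_{j_n}}\ln\Theta .
\]
\end{corollary}

\pf Here $\cL_\sd$ is the identity and $\Theta^{[0]}=\theta(\nu^{[0]})$. The $\mathcal A$-periods of $\overline\Omega_n(\,\cdot\,;\alpha_\bk)$ are the products of those of $\alpha_\bk$. So the periods of $\omega_n$ are the cumulants of $\oint_{\mathcal A}\eta+2\ii\pi\bk$ for the weights $\mu_\bk$. \epf

The last formula gives the period conditions which fix the holomorphic part, as requested in \cite{BBE}.

\section{Proof of Theorem~\ref{main}}\label{S4}

We first write the kernel as a local operator applied to a theta function. The part of this operator located at $\rr$ does not depend on $\nu$. We identify it by letting $\nu$ vary and extracting a Fourier coefficient from the loop equations.

\subsection{A determinantal formula}

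Let $\Lambda\subset H^M$ be cut out by $\ell_1,\dots,\ell_m$ as in Section~\ref{S23}, let $\nu$ be arbitrary, and put $V=H^0(\Sigma,\cS_\nu(M\Gamma))$. We call $(\nu,\Lambda)$ \emph{acyclic} if $H^1(\Sigma,\cS_\nu(M\Gamma))=0$ and the $\ell_i^{[0]}$ restrict to a basis of $V^*$. In that case $m=M|\Gamma|$ by Riemann--Roch. Put
\[
\Xi(u;v)=\theta\Big(\nu+\int_v^u\bh\Big)\,\cE(u;v).
\]

\begin{lemma}\label{det}
Let $(\nu,\Lambda)$ be acyclic, and work modulo $\hbar^N$. For $z'\notin\Gamma$, there is a unique $\nu$-spinor $K_{\nu,\Lambda}(\cdot,z')$ with a simple pole of residue $1$ at $z'$, with germ at $\Gamma$ in $\Lambda$, and with no other pole. Moreover $\cL_\Lambda\Xi(u;v)$ is invertible, and
\begin{equation}\label{detf}
\det_{1\leq a,b\leq n}K_{\nu,\Lambda}(z_a,z'_b)=\frac{\cL_\Lambda\,\Xi(z,u;z',v)}{\cL_\Lambda\,\Xi(u;v)}.
\end{equation}
\end{lemma}

\pf If a $\nu$-spinor has its germ in $\Lambda$ and no pole outside $\Gamma$, its lowest coefficient lies in $V$ and is killed by the $\ell_i^{[0]}$. So the spinor vanishes. This proves uniqueness.

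The expression $\Xi$ is antisymmetric in the $u_i$ and in the $v_j$, and it is a $\nu$-spinor in each $u_i$. Its residue at $u_1=v_1$ is $\Xi$ of the remaining variables. The monomial extracted by $\ell_1^*\cdots\ell_m^*$ has the same degree as the Vandermonde factor of $\prod_{i<j}E(v_j,v_i)$. Hence this operation amounts to removing that factor and setting $v=v^0$, the list in which each point of $\Gamma$ occurs $M$ times. For a constant $c\neq0$, we obtain
\begin{equation}\label{slater}
\ell_1^*\cdots\ell_m^*\,\Xi(u;v)=c\ \theta\Big(\nu+\int_{v^0}^u\bh\Big)\prod_{i<j}E(u_i,u_j)\prod_{i}\prod_{p\in\Gamma}E(u_i,p)^{-M}.
\end{equation}
The coefficient of $\hbar^0$ in \eqref{slater} lies in $\bigwedge^mV$. It is non-zero by Riemann's theorem, since no non-zero element of $V$ vanishes at $m$ generic points. As the $\ell_i^{[0]}$ form a basis of $V^*$, the denominator of \eqref{detf} is invertible.

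Let $G_n$ be the right-hand side of \eqref{detf}. It is a $\nu$-spinor in $z_1$, with poles of order at most $M$ at $\Gamma$. It is killed by each $\ell_i$, by antisymmetry in $(z_1,u_i)$. Its other poles are simple and lie at the $z'_b$, with residues $(-1)^{b+1}G_{n-1}$, where $z_1$ and $z'_b$ are omitted. So $G_1=K_{\nu,\Lambda}$ exists. By uniqueness, $G_n=\sum_b(-1)^{b+1}K_{\nu,\Lambda}(z_1,z'_b)\,G_{n-1}$, which is the Laplace expansion of the determinant. \epf

Now take $\Gamma=\rr$ and $\Lambda_\rr=\bigoplus_r\Lambda_r$, and write $\cL_\rr$ for the operator \eqref{Lop}. Since $\Lambda_r\equiv H_r^+$ modulo $\hbar$, there are $M$ forms $\ell_i$ at each $r$, and we may take them congruent to the $M$ polar coefficients. We order them so that $u_i$ and $v_i$ lie near the same point. The pair $(\nu,\Lambda_\rr)$ is acyclic whenever $\theta(\nu^{[0]})\neq0$. Put
\[
\widetilde Z(\alpha)=\cL_\rr\Big[\cE(u;v)\exp\int_v^u\alpha\Big].
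\]
This is a polynomial in finitely many Taylor coefficients of $\alpha$ at $\rr$. The Vandermonde argument, applied to $v$ and then to $u$, shows that it is a non-zero constant modulo $\hbar$. Expanding $\theta$ in its Fourier series and using \eqref{fact}, we find for $u',v'$ outside $\rr$:
\begin{multline}\label{four}
\cL_\rr\Big[\Xi(u',u;v',v)\exp\int_v^u\alpha\Big]\\
=\cE(u';v')\sum_\bk\e^{\ii\pi\bk\cdot\tau\bk+2\ii\pi\bk\cdot(\nu+\int_{v'}^{u'}\bh)}\ \widetilde Z\big(\alpha+2\ii\pi\,\bk\cdot\bh+B_{u',v'}\big).
\end{multline}

We will also need the following identity:
\begin{equation}\label{ct}
\text{constant term of}\quad\cE(z;z')\,\e^{\int_{z'}^z\alpha}\,Z(\alpha+B_{z,z'})\ =\ Z(\alpha)\,\overline\Omega_n(z;\alpha).
\end{equation}
To see it, put $\epsilon_a=x(z_a)-x(z'_a)$ and trivialize half-differentials by $\sqrt{\dd x}$. We have $1/E(z_a,z'_a)=\epsilon_a^{-1}(1+O(\epsilon_a^2))$. By \eqref{fact}, the constant term is the coefficient of $\epsilon_1\cdots\epsilon_n$ in
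\[
\exp\Big(\sum_a\epsilon_a\alpha(z_a)+\sum_{a<b}\epsilon_a\epsilon_bB(z_a,z_b)+\ln Z\Big(\alpha+\sum_a\epsilon_aB(z_a,\cdot)\Big)\Big),
\]
and this coefficient is $Z(\alpha)\overline\Omega_n(z;\alpha)$. The same identity holds for $\widetilde Z$ and the forms $\widetilde\Omega_n$ obtained from it by \eqref{Om}.

\subsection{Loop equations for the auxiliary kernels}

Let $\nu\in\C^\gen$ with $\theta(\nu)\neq0$. By uniqueness, the kernels $K_{\nu,\Lambda_\rr}$ for the different values of $N$ are the truncations of a single series $K_\nu$.

\begin{lemma}\label{aux}
The correlators of $K_\nu$ satisfy the loop equations.
\end{lemma}

\pf Fix $r\in\rr$. Let $\Phi(x)$ be the $e\times e$ matrix with rows $\hat\phi_r(z)/\sqrt{\dd x}$, for $z\in\fib_r(x)$. Let $\hat\psi_r(z)/\sqrt{\dd x}$ be the columns of $\Phi^{-1}$. With $Y=\mathrm{diag}(y(z))$, equation \eqref{ode} gives $Y\Phi-\hbar\,\partial_x\Phi=\Phi\bL_r$. We claim that, for $z,z'$ near $r$ and generic $w$,
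\begin{equation}\label{locK}
\begin{gathered}
K_\nu(z,w)=\hat\phi_r(z)\,c(x,w),\qquad K_\nu(w,z')=c^*(w,x')\,\hat\psi_r(z'),\\
K_\nu(z,z')=\hat\phi_r(z)\Big(\frac{\mathbf 1}{x-x'}+C(x,x')\Big)\hat\psi_r(z'),
\end{gathered}
\end{equation}
where $c$, $c^*$ and $C$ are holomorphic in $x=x(z)$ and $x'=x(z')$ at $x(r)$.

The first formula is the definition of $K_\nu$. By \eqref{detf}, $K_\nu$ is also meromorphic in $z'$, with poles only at $z$ and at $\rr$. For $a\in\Lambda_r$, put $F(z)=\Res_{z'\to r}K_\nu(z,z')a(z')$. This is a $\nu$-spinor without poles outside $\rr$, and its germs at the other points of $\rr$ lie in their lattices. For $z$ inside a small circle around $r$,
\[
F(z)=a(z)+\frac1{2\ii\pi}\oint K_\nu(z,z')a(z'),
\]
so its germ at $r$ lies in $\Lambda_r$. Hence $F=0$. For a meromorphic row $c^*(x)$ and a column $b(x)$, the residue of $(c^*\hat\psi_r)(\hat\phi_rb)$ at $r$ equals the residue of $c^*b\,\dd x$ at $x(r)$. Thus the vanishing of $F$ for all $a$ gives the second formula.

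The difference $K_\nu(z,z')-\hat\phi_r(z)\hat\psi_r(z')/(x-x')$ has no pole along $x=x'$. So it can be written $\hat\phi_r(z)C(x,x')\hat\psi_r(z')$, where $C$ has poles at most along $x=x(r)$ and $x'=x(r)$. The first two formulas exclude these poles. This proves \eqref{locK}.

Let $X$ be the matrix indexed by $\fib_r(x)$ with entries $K_\nu(z,z')/\dd x$ off the diagonal and $\omega_1(z)/\dd x$ on it. By \eqref{locK}, $X=(\partial_x\Phi)\Phi^{-1}+\Phi\,C(x,x)\,\Phi^{-1}$. Hence $\hbar X-Y=\Phi(\hbar C-\bL_r)\Phi^{-1}$. Let $K_w$ be the matrix $K_\nu(w_i,w_j)$, with $\omega_1(w_i)$ on the diagonal. Expanding the determinant below in minors, after conjugating it by $\mathrm{diag}(\Phi,\mathbf 1)$, we get
\[
\det\begin{pmatrix}t-\bL_r(x)+\hbar\,C(x,x)&\hbar\,c(x,w_j)\\ c^*(w_i,x)&K_w\end{pmatrix}=\overline\omega_n(w)\prod_{z\in\fib_r(x)}(t-y(z))+\hbar\,Q_n(t,x;w).
\]
The determinant and the product are holomorphic at $x(r)$, so $Q_n$ is too. \epf

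\subsection{Identification of the local operator}

\begin{lemma}\label{uniq}
Modulo $\hbar^N$, there is at most one solution of the loop equations such that the forms $\omega_n-\delta_{n,2}B$ have poles only at $\rr$ and zero $\mathcal A$-periods.
\end{lemma}

\pf Suppose that two solutions differ. Take $j$ minimal, then $n$ minimal, such that the difference $\Delta$ of the two forms $\omega_{n+1}^{[j]}$ is non-zero. In the difference of the two expressions $Q_n^{[j]}$, only the terms with $|I|=1$ remain. Thus
\[
\sum_{z\in\fib_r(x)}\frac{\Delta(z,w)}{\dd x}\prod_{z'\in\fib_r(x)\setminus\{z\}}\big(t-y(z')\big)
\]
is holomorphic at $x(r)$. Setting $t=y(z)$, we see that $\frac{\Delta(z,w)}{\dd x}\prod_{z'\neq z}(y(z)-y(z'))$ is holomorphic at $r$. Since $\dd y(r)\neq0$, the product vanishes to order exactly $e-1$, as does $\dd x$. So $\Delta(\cdot,w)$ is holomorphic on $\Sigma$. Its $\mathcal A$-periods vanish, hence $\Delta=0$, a contradiction. \epf

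\begin{proposition}\label{ident}
$\widetilde Z(\alpha)=\widetilde Z(0)\,Z(\alpha)$ modulo $\hbar^N$.
\end{proposition}

\pf Apply \eqref{detf}, \eqref{four} with $\alpha=0$, and \eqref{ct}. They show that the non-connected correlators of $K_\nu$, multiplied by $\cL_\rr\Xi(u;v)$, are equal to
\[
\sum_\bk\e^{\ii\pi\bk\cdot\tau\bk+2\ii\pi\bk\cdot\nu}\ \widetilde Z(2\ii\pi\,\bk\cdot\bh)\ \overline{\widetilde\Omega}_n(z;2\ii\pi\,\bk\cdot\bh).
\]
Insert this expression in the linear formula \eqref{loop}, and take any coefficient of the polar part at $x(r)$. The result is an entire Fourier series in $\nu$. By Lemma~\ref{aux}, it vanishes when $\theta(\nu)\neq0$, hence everywhere. In particular its term $\bk=0$ vanishes. This says that the forms $\widetilde\Omega_n(\,\cdot\,;0)$ satisfy the loop equations.

In each variable, $\widetilde\Omega_n(\,\cdot\,;0)-\delta_{n,2}B$ is a linear combination of the Taylor coefficients of $B(z,\cdot)$ at $\rr$. So it has poles only at $\rr$ and zero $\mathcal A$-periods. Lemma~\ref{uniq} now gives $\widetilde\Omega_n(\,\cdot\,;0)=\omega_n^{\rm TR}$. In other words, $\ln\widetilde Z$ and $\ln Z$ have the same derivatives $\delta_{z_1}\cdots\delta_{z_n}$ at $\alpha=0$, for all $n\geq1$.

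The Taylor coefficients of $B(z,\cdot)$ at $\rr$ are linearly independent as forms in $z$, because their principal parts are. Hence the jets of $B(z,\cdot)$ span all jets at $\rr$ of any given order. The polynomials $\ln(\widetilde Z/\widetilde Z(0))$ and $\ln Z$ therefore coincide. \epf

\subsection{End of the proof}\label{S44}

Return to the system, with $\eta$, $\nu$ and $f$ as in Proposition~\ref{abel}. Take $\Gamma=\rr\cup\sd$ and $\Lambda=\bigoplus_r\e^{-\int_r\eta}\Lambda_r\oplus\Lambda_\sd$.

The entries of $f^{[0]}$ form a basis of the meromorphic sections of $\cS_\nu$ over $\C(x)$. So the sheaf on $\widehat\C$ whose stalks are the modules $\Lambda_{x_0}$ modulo $\hbar$ is isomorphic to $\cO(-1)^d$, and it has no cohomology. It is a subsheaf of $x_*\cS_\nu(M\Gamma)$, and the quotient is a torsion sheaf whose sections are identified with $\C^m$ by the $\ell_i^{[0]}$. The long exact sequence shows that $(\nu,\Lambda)$ is acyclic. Each point of $\rr$ accounts for $M$ of the $M|\Gamma|$ linear forms, so $\Lambda_\sd$ accounts for $M|\sd|$.

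For generic $z'$, the expression $K(z,z')\,\e^{-\int_{z'}^z\eta}$ equals $f(z)$ times a constant column, divided by $x(z)-x(z')$. It has residue $1$ at $z'$. It has no pole at the other points of that fibre, since the projectors are orthogonal. Its germ above any other $x_0$ lies in $\Lambda_{x_0}$. So it equals $K_{\nu,\Lambda}(z,z')$, and \eqref{detf} applies.

The lattice $\e^{-\int_r\eta}\Lambda_r$ is cut out by the forms $a\mapsto\ell_i(\e^{\int_r\eta}a)$. Inserting the factors $\exp(-\int_r^{v_j}\eta)$ does not affect the action of the $\ell_j^*$, since they equal $1$ at $v=v^0$. Therefore
\[
\cL_\Lambda X=\cL_\sd\,\cL_\rr\Big[X\exp\int_v^u\eta\Big],
\]
where the integral involves only the variables attached to $\rr$. Now apply \eqref{four} with $\alpha=\eta$, and then Proposition~\ref{ident}. The numerator and the denominator of \eqref{detf} become those of \eqref{mainK}, multiplied by the unit $\widetilde Z(0)$. This proves \eqref{mainK} and the invertibility of its denominator.

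Finally, by \eqref{fact},
\[
\e^{\int_{z'}^z\eta}\mu_\bk(z,u;z',v)=\frac{\mu_\bk(u;v)}{Z(\alpha)}\ \cE(z;z')\,\e^{\int_{z'}^z\alpha}\,Z(\alpha+B_{z,z'}),\qquad\alpha=\alpha_\bk(u;v).
\]
Taking constant terms with \eqref{ct} gives \eqref{mainW}. \epf

\section{The TT property}\label{S5}

\subsection{A necessary and sufficient condition}

In our notation, \cite[Definition 3.3]{BBE} reads as follows. The system has the \emph{TT property} if:
\begin{itemize}
\item[$\bullet$] $\omega_n^{[k]}=0$ unless $k\equiv n$ modulo $2$ and $k\geq n-2$;
\item[$\bullet$] the $\omega_n^{[k]}$ have poles only at $\rr$, except for $\omega_2^{[0]}$, whose only pole is the diagonal.
\end{itemize}
As in \cite{BBE}, no pole is allowed at the double points or above $\cP$. We treat all singular points of the plane curve like double points.

\begin{theorem}\label{crit}
The following statements are equivalent.
\begin{itemize}
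\item[(i)] The system has the TT property.
\item[(ii)] $\gen=0$, and $\omega_1,\omega_2,\omega_3$ have no pole along $\{z_1=p\}$ for any $p\notin\rr$.
\item[(iii)] $\gen=0$, there is no defect, and $(\Tr\bP\bL-y)\dd x$ is holomorphic above $\cP$.
\item[(iv)] $\omega_n=\omega_n^{\rm TR}$ for all $n\geq1$.
\end{itemize}
When they hold, the kernel is given, in a global coordinate $z$, by
\[
K(z,z')=\frac{\sqrt{\dd z\,\dd z'}}{z-z'}\,\exp\Big(\sum_{\substack{g\geq0,\ n\geq1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\int_{z'}^z\!\cdots\!\int_{z'}^z\omega_n^{(g)}\Big).
\]
\end{theorem}

The proof requires one more lemma.

\begin{lemma}\label{23}
Let $p\notin\rr$. If $\omega_2$ and $\omega_3$ have no pole along $\{z_1=p\}$, then $p$ is not a defect.
\end{lemma}

\pf Write $x_i=x(z_i)$, and put
\[
a=K(z_1,z_2)K(z_2,z_3)K(z_3,z_1)=\frac{\big(\phi(z_3)\bP(z_1)\psi(z_2)\big)\big(\phi(z_2)\psi(z_3)\big)}{(x_1-x_2)(x_2-x_3)(x_3-x_1)}\,\dd x_1\dd x_2\dd x_3 .
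\]
Let $b$ be the same expression with $z_2$ and $z_3$ exchanged. The vectors $\psi^{[0]}(z_2)$ span $\C^d$ as $z_2$ varies, and so do the $\phi^{[0]}(z_3)$. Hence $\bP\,\dd\xi$ is holomorphic at $p$ if and only if $a$ is holomorphic at $z_1=p$ for generic $z_2,z_3$. The same equivalence holds for the coefficients of $\hbar^0$.

By \eqref{om1}, $a+b=\omega_3$ and $ab=-\omega_2(z_1,z_2)\omega_2(z_2,z_3)\omega_2(z_3,z_1)$. So $a$ and $b$ are the roots of a monic quadratic polynomial whose coefficients are holomorphic at $z_1=p$. It follows that $a^{[0]}$ is holomorphic there, and so is $\bP^{[0]}\dd\xi$. As in the proof of Proposition~\ref{abel}, the value $\mathbf Q$ of $\bP^{[0]}\dd\xi/\dd\zeta$ at $p$ is non-zero. It has rank one, so $\phi^{[0]}(z_2)\mathbf Q\psi^{[0]}(z_2)$ does not vanish identically.

At $z_1=p$, the forms $a^{[0]}$ and $b^{[0]}$ therefore have simple poles along $z_2=z_3$, with opposite non-zero residues. Hence $a^{[0]}-b^{[0]}$ is a unit at $z_1=p$ for generic $z_2,z_3$. The quadratic equation expresses $(a^{[0]}-b^{[0]})\,a^{[k]}$ in terms of its coefficients and of the $a^{[j]}$ with $j<k$. By induction, every $a^{[k]}$ is holomorphic at $z_1=p$. \epf

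\noindent\textbf{Proof of Theorem~\ref{crit}.} Assume (i). By Lemma~\ref{23} there is no defect. At order $\hbar^0$ we have $Z=1$, and Corollary~\ref{nodef} gives, for $n\geq3$,
\[
\omega_n^{[0]}(z_1,\dots,z_n)=\sum_{j_1,\dots,j_n}\big(\partial_{j_1}\cdots\partial_{j_n}\ln\theta\big)(\nu^{[0]})\,h_{j_1}(z_1)\cdots h_{j_n}(z_n).
\]
These forms vanish by (i). So $\theta$ is the exponential of a quadratic polynomial, and it has no zero. This forces $\gen=0$, and (ii) follows.

Lemma~\ref{23} and \eqref{om1} show that (ii) implies (iii).

Assume (iii). By \eqref{om1}, $\omega_1$ is holomorphic outside $\rr$. By Corollary~\ref{nodef}, $\eta$ then has no pole, so $\eta=0$. The sum over $\bk$ has a single term, which gives (iv). The same corollary gives $K(z,z')=Z(B_{z,z'})/E(z,z')$, and \eqref{proj} turns this into the stated formula.

Finally, (iv) implies (i) by the properties of the recursion recalled in Section~\ref{S3}. \epf

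\subsection{Classification of the systems without defects}

\begin{theorem}\label{class}
Let $x,y$ generate the function field of a compact Riemann surface $\Sigma$. Let $\cP$ be a finite set containing $\infty$ and the images of the poles of $y$. Assume that the plane curve is smooth at each zero of $\dd x$ which is not above $\cP$. Then $\bL\mapsto(\eta,\nu)$ is a bijection between:
\begin{itemize}
\item[$\bullet$] the systems with this spectral curve, with poles in $\cP$ and without defects, up to conjugation by $\mathrm{GL}_d(\C[[\hbar]])$;
\item[$\bullet$] the pairs $(\eta,\nu)$ such that $\eta$ has poles only above $\cP$ and $\theta(\nu^{[0]})\neq0$, up to $(\eta,\nu)\sim(\eta+2\ii\pi\,\bk\cdot\bh,\ \nu+\tau\bk+\bk')$ for $\bk,\bk'\in\mathbb Z^\gen$.
\end{itemize}
In particular, if $\gen=0$, there is exactly one such system with the TT property, up to conjugation.
\end{theorem}

The proof is given in Appendix~\ref{AppB}.

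\section{Examples}\label{S6}

\subsection{Generic systems}

Let $\bL=\bA(x)/q(x)$, where $q$ is a polynomial and the coefficients of $\bA$ are matrix polynomials of degree at most $D$, with $D\geq\max(1,\deg q-1)$. Suppose that the spectral curve of $\bA^{[0]}$ is smooth and irreducible. Suppose also that $\bA^{[0]}$ has simple eigenvalues at the zeroes of $q$, and that its coefficient of degree $D$ has simple eigenvalues. These conditions hold for generic $\bA^{[0]}$. By Proposition~\ref{suff}~(a) and (b) with $\bD=\mathbf 1$, there is no defect. So Corollary~\ref{nodef} applies whatever the higher coefficients $\bA^{[k]}$ are. This includes generic Fuchsian systems of any rank.

By \eqref{rec}, each $\omega_n^{[k]}$ depends continuously on finitely many of the $\bL^{[j]}$. So for an arbitrary system, each $\omega_n^{[k]}$ is also a limit of expressions given by Corollary~\ref{nodef}.

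\subsection{Cubic curves}

For arbitrary $a,b,c\in\C[[\hbar]]$, let
\[
\bL(x)=\begin{pmatrix}a&x-b\\x^2+bx+c&-a\end{pmatrix},\qquad-\det\bL=x^3+(c-b^2)x+a^2-bc .
\]
Proposition~\ref{suff}~(b), with $x=\zeta^{-2}$, $\bD=\mathrm{diag}(\zeta,1)$ and $m=6$, shows that the point at infinity is not a defect. The idempotent $\bD^{-1}\bP\bD$ commutes with $\bA$ modulo $\zeta^5$. Hence $\Tr(\bP\bL)\,\dd x$ and $\sqrt{-\det\bL}\,\dd x$ have the same principal part at infinity. So $\omega_1$ is holomorphic there if and only if $c-b^2$ does not depend on $\hbar$.

If the cubic has simple roots at $\hbar=0$, then $\gen=1$. In that case TT fails for every choice of $a,b,c$, and Corollary~\ref{nodef} computes the whole expansion.

The $(3,2)$ model of \cite{BBE} corresponds to $a=\frac12\hbar\dot u$, $b=u$ and $c=\frac12\hbar^2\ddot u-2u^2$. The condition on $c-b^2$ is then guaranteed by the Painlev\'e~I equation $\frac12\hbar^2\ddot u-3u^2=t$. For the formal solution with $t\neq0$, the curve has a double point at $x=u^{[0]}$. It carries no defect, by Proposition~\ref{suff}~(c) with $\bM=\left(\begin{smallmatrix}0&1\\x+2u&0\end{smallmatrix}\right)$. Theorem~\ref{crit} thus recovers TT for this model, with no need for an insertion operator or a symmetry argument.

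\appendix

\section{Proofs of Proposition~\ref{suff} and Lemma~\ref{local}}\label{AppA}

\noindent\textbf{Proof of Proposition~\ref{suff}.} Let $\mathbf Q$ be an idempotent series with $\hbar\,\partial\mathbf Q=[\mathbf N,\mathbf Q]$, where $\mathbf N$ is holomorphic and the derivation $\partial$ preserves holomorphic germs. Suppose that $\mathbf Q^{[0]}$ projects on an eigenvalue of $\mathbf N^{[0]}$ which is simple at the point considered. Then $\mathbf Q^{[0]}$ is holomorphic, and $\mathrm{ad}\,\mathbf N^{[0]}$ has a holomorphic inverse on the off-diagonal blocks. The recursion \eqref{rec}, written for $\mathbf Q$, shows that $\mathbf Q$ is holomorphic.

In case (a), $p$ is unramified and $y(p)$ is a simple eigenvalue. We take $\mathbf Q=\bP$, $\mathbf N=\bL$ and $\partial=\partial_x$.

In case (b), we take $\mathbf Q=\bD^{-1}\bP\bD$, $\partial=\zeta^m\partial_\zeta$ and $\mathbf N=\bA-\hbar\,\bD^{-1}\partial\bD$. Then $\bP=O(\zeta^{1-e})$, so $\bP\,\dd\xi$ is holomorphic.

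In case (c), put $\mathbf X=\hbar\,\partial_t\bP-[\bM,\bP]$. It satisfies $\hbar\,\partial_x\mathbf X=[\bL,\mathbf X]$ and $\mathbf X=\bP\mathbf X+\mathbf X\bP$. Its lowest coefficient commutes with $\bL^{[0]}$ and is off-diagonal relative to $\bP^{[0]}$, so $\mathbf X=0$. We take $\mathbf Q=\bP$, $\mathbf N=\bM$ and $\partial=\partial_t$. \epf

\noindent\textbf{Proof of Lemma~\ref{local}.} The eigenvalues $y(z)$, for $z\in\fib_r(x)$, are separated from the others near $x(r)$. So $\bL^{[0]}$ can be block diagonalized holomorphically. Since $\mathrm{ad}\,\bL^{[0]}$ is invertible on the off-diagonal blocks, these blocks can be removed at each higher order. By uniqueness of the projector, $\bG^{-1}\bP\bG$ lies in the first block near $r$, and in the second block near the other points of the fibre.

Write $\phi\bG=(\phi_r,0)$ near $r$, and let $\psi_r$ be the corresponding block of $\bG^{-1}\psi$. The entries of $\phi_r^{[0]}$ span an $\cO_{x(r)}$-module which is stable under $y$. As $\dd y(r)\neq0$, we have $\cO_{x(r)}[y]=\cO_r$, so this module is a fractional ideal of $\cO_r$. After changing $\bG$ and rescaling $\phi$, we may assume that $\phi_r^{[0]}=(1,\zeta,\dots,\zeta^{e-1})$. Then $\psi_r^{[0]}=\frac1e(1,\zeta^{-1},\dots,\zeta^{1-e})^T$. From $\lambda=\hbar(\partial_x\phi_r)\psi_r+\phi_r\bL_r\psi_r$ and $\phi_r\psi_r=1$, we get
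\[
\lambda^{[1]}\dd x=\frac{e-1}2\,\frac{\dd\zeta}\zeta+\phi_r^{[0]}\bL_r^{[1]}\psi_r^{[0]}\,\dd x .
\]
The last term is holomorphic. So $\sqrt{\dd x}\,\exp(-\int\lambda^{[1]}\dd x)$ is a non-vanishing holomorphic half-differential.

Let $W$ be the determinant of the rows $\phi_r(z)$, for $z\in\fib_r(x)$. Then
\[
\sum_{z\in\fib_r(x)}\lambda(z)=\Tr\bL_r+\hbar\,\partial_x\ln W.
\]
The ratio $W/W^{[0]}=1+O(\hbar)$ is single-valued and meromorphic in $x$, and so is its logarithm. Hence $\lambda^{[k]}\dd x$ has no residue at $r$ for $k\geq2$. Therefore $\hat\phi_r$ is meromorphic at $r$, with the stated leading term. \epf

\section{Proof of Theorem~\ref{class}}\label{AppB}

\noindent\emph{The map is well defined.} For a system without defects, Corollary~\ref{nodef} and \eqref{om1} show that $\theta(\nu^{[0]})\neq0$ and that $\eta$ has poles only above $\cP$. If $\eta$ and $\eta'$ both satisfy Proposition~\ref{abel}, then $\exp\int(\eta-\eta')$ is holomorphic and invertible everywhere, with trivial $\mathcal A$-multipliers. So $\eta-\eta'=2\ii\pi\,\bk\cdot\bh$, and the two pairs are equivalent. Conjugating $\bL$ multiplies $\hat\phi$ by a constant matrix and does not change the pair.

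\medskip
\noindent\emph{Injectivity.} By Corollary~\ref{nodef}, the pair determines $K$. Let $z'$ run over a generic fibre. The values $\hat\psi(z')$ form an invertible matrix, so $K$ determines $\hat\phi$ up to right multiplication by an element of $\mathrm{GL}_d(\C[[\hbar]])$. By \eqref{ode}, it determines $\bL$ up to conjugation.

\medskip
\noindent\emph{Surjectivity.} Let $(\eta,\nu)$ be given. For $r\in\rr$, let $\bL_r(x)$ be the matrix of multiplication by $y$ in the basis $1,\zeta,\dots,\zeta^{e-1}$ of $\cO_r$ over $\cO_{x(r)}$. The proof of Lemma~\ref{local} applies to this local system and gives a lattice $\Lambda_r$. Attach the lattice $\e^{-\int_r\eta}\Lambda_r$ to each $r\in\rr$, and $H_p^+[[\hbar]]$ to every other point. Away from $\cP$, these lattices are stable under the operator
\[
\mathcal D=\sqrt{\dd x}\circ\big(y-\hbar\,\partial_x-\hbar\,\eta/\dd x\big)\circ\frac1{\sqrt{\dd x}} .
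\]
Since $\theta(\nu^{[0]})\neq0$, Lemma~\ref{det} provides a kernel $K'$ for these lattices, to all orders. Choose a generic $x_*$, with fibre $z'_1,\dots,z'_d$, and put $f_b=(x-x_*)K'(\cdot,z'_b)$.

The bundle $x_*\cS_\nu$ has no cohomology, so it is isomorphic to $\cO(-1)^d$. The $f_b^{[0]}$ are global sections of its twist by $\cO(1)$, which is trivial. They are independent at $x_*$, so they form a frame everywhere. Hence the entries of the row $f=(f_b)$, or of $f/x$ at infinity, form a basis of the lattice above each point of $\widehat\C$.

The equation $\mathcal Df=f\bL$ now defines a series $\bL$ of rational matrices with poles in $\cP$. Its leading term is the matrix of multiplication by $y$, so it has the prescribed spectral curve. The row $\hat\phi=f\,\e^{\int\eta}$ satisfies \eqref{ode}.

Let $f^*$ be the column defined by $\sum_{x(z)=x}f^*(z)f(z)=\mathbf 1\,\dd x$. The WKB projector is $\bP=f^*f/\dd x$. The entries of $f^*$, or of $f^*/x$ at infinity, annihilate the lattices under the residue pairing. Since $H_p^+$ is its own annihilator, they are holomorphic at every $p\notin\rr$. Thus $\bP\,\dd\xi$ is holomorphic outside $\rr$. The system has no defect, and its pair is $(\eta,\nu)$.

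\medskip
If $\gen=0$, then by Theorem~\ref{crit} and Corollary~\ref{nodef} the TT property corresponds to $\eta=0$. This proves the last assertion. \epf

\end{document}
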